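\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dep}{dep}

\begin{document}

\title{Stable arithmetic regularity with the optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Terry and Wolf proved that a $k$-stable subset of $\F_p^n$ has density within $\e$ of $0$ or $1$ on every coset of a subspace whose codimension is polynomial in $1/\e$. Conant later obtained, in an arbitrary finite group, a subgroup with this property of index $O_k(\e^{-N_k})$, where $N_k$ is triply exponential in $k$.

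We show that index $\exp(O(k^3\log^2k))\,\e^{-(k-1)}$ suffices in every finite group, and that the exponent $k-1$ is best possible in $\F_p^n$ for every $k$ and $p$. The optimal codimension is therefore $(k-1)\log_p(1/\e)$ up to an additive error polynomial in $k$. For the stronger approximation considered by Conant we show that the optimal exponent is $2^{\Theta(k)}$. The proof also gives a polynomial bound, in place of Hodges's exponential one, on the height of a tree in a $k$-stable graph.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Regularity lemmas become far more efficient in the presence of model-theoretic stability. Malliaris and Shelah \cite{MS} discovered this for graphs: if a graph contains no half-graph of height $k$, then it has a regular partition into polynomially many parts, with no irregular pairs and with all densities near $0$ or $1$. Terry and Wolf \cite{TW1} found the corresponding strengthening of Green's arithmetic regularity lemma \cite{Green}. In this paper we determine the exponent in their theorem.

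A subset $A$ of a group $G$ is \emph{$k$-stable} if there are no $a_1,\dots,a_k,b_1,\dots,b_k\in G$ such that $a_ib_j\in A$ exactly when $i\leq j$. When $G$ is finite, a subgroup $H$ is \emph{$\e$-good for $A$} if every $g\in G$ satisfies $|gH\cap A|\leq\e|H|$ or $|gH\setminus A|\leq\e|H|$. The main theorem of \cite{TW1} provides, for each $k$-stable $A\subseteq\F_p^n$ with $n$ large, an $\e$-good subspace of codimension $O_k(\e^{-O_k(1)})$.

Conant, Pillay and Terry \cite{CPT} extended this result to all finite groups without an explicit bound, and Terry and Wolf \cite{TW2} obtained index $\exp(\e^{-O_k(1)})$ in finite abelian groups. The best bound known to us, even in $\F_p^n$, is due to Conant \cite[Theorem 1.3 and Remark 3.9]{Conant}. It holds in all finite groups, and gives index
\[
O_k(\e^{-N_k}),\qquad\text{where } N_k=k^{2^{2^{2k}}}.
\]
We replace $N_k$ by $k-1$. Throughout, implied constants without subscripts are absolute.

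\begin{theorem}[Main result]\label{thm:main}
For every $k\geq2$ there is a constant $C_k=\exp(O(k^3\log^2k))$ such that the following holds. Suppose that $G$ is a finite group, that $A\subseteq G$ is $k$-stable, and that $\e\in(0,1)$. Then $G$ has a subgroup of index at most $C_k\e^{-(k-1)}$ which is $\e$-good for $A$.
\end{theorem}

The exponent cannot be lowered, even in the setting of \cite{TW1}.

\begin{corollary}[The optimal codimension]\label{cor:ff}
Given $k\geq2$, $\e\in(0,1)$ and a prime $p$, let $c(k,\e,p)$ be the least $c$ such that, for all $n$, every $k$-stable subset of $\F_p^n$ has an $\e$-good subspace of codimension at most $c$. Then
\[
(k-1)\log_p(1/\e)-2(k-1)\leq c(k,\e,p)\leq(k-1)\log_p(1/\e)+O(k^3\log^2k).
\]
\end{corollary}

If $H$ is $\e$-good for $A$, then some union $D$ of left cosets of $H$ satisfies $|A\triangle D|\leq\e|G|$. In abelian groups of bounded exponent, Alon, Fox and Zhao \cite{AFZ} obtained such an approximation with index $\e^{-d-o(1)}$ for sets of VC-dimension $d$; see also Sisask \cite{Sisask}. A $k$-stable set has $d\leq k-1$, but their theorem allows exceptional cosets and so does not produce a good subgroup.

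Conant's theorem in fact gives the stronger approximation $|A\triangle D|\leq\e|H|$. Here too we reduce the exponent, and it turns out that the truth is exponential in $k$.

\begin{theorem}[Approximation to within a fraction of one coset]\label{thm:strong}
Let $\e\in(0,1)$.
\begin{enumerate}[(a)]
\item Let $k\geq2$, and let $A$ be a $k$-stable subset of a finite group $G$. There are a subgroup $H$ of index at most $(C_k/\e)^{2^{k-1}-1}$ and a union $D$ of left cosets of $H$ with $|A\triangle D|\leq\e|H|$.
\item Let $k\geq5$, let $p$ be prime, and suppose that $\e<1/(4p^2)$. For all large $n$ there is a $k$-stable $A\subseteq\F_p^n$ such that every subgroup $H$ admitting such a set $D$ has index at least $(4p^2\e)^{-2^{\lfloor(k-1)/4\rfloor}}$.
\end{enumerate}
\end{theorem}

The arguments of \cite{MS,TW1,TW2} rely on a theorem of Hodges \cite{Hodges}, according to which a $k$-stable graph contains no tree of height $2^{k+1}-2$ (see \cite{CT} for a recent account). Here a \emph{tree of height $h$} consists of vertices $a_\tau$, for $\tau\in\{0,1\}^h$, and $b_\sigma$, for $\sigma\in\{0,1\}^{<h}$, such that whenever $\sigma$ is a proper initial segment of $\tau$, the vertex $a_\tau$ is adjacent to $b_\sigma$ exactly when the digit of $\tau$ following $\sigma$ is $1$. The greatest such height is the Littlestone dimension of the graph. Our bound on $C_k$ rests on the following improvement.

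\begin{theorem}[Stable graphs have trees of polynomial height]\label{thm:tree}
Let $k\geq2$. If a graph has no vertices $a_1,\dots,a_k,b_1,\dots,b_k$ with $a_i$ adjacent to $b_j$ exactly when $i\leq j$, then every tree in it has height $O(k^2\log k)$.
\end{theorem}

In closely related work, Hatami and Lalov \cite{HL} recently improved the doubly exponential comparison between the Littlestone dimension and its dual which follows from Hodges's theorem.

We borrow two ideas from earlier work on arithmetic regularity. The first, from \cite{AFZ}, is that Haussler's packing lemma makes approximate stabilisers large. The second, from \cite{Conant}, is that stability creates a range of scales on which the approximate stabiliser does not change, so that it is a subgroup. To these we add a way of merging two half-graphs into a longer one (Lemma \ref{lem:merge}). It allows us to show, roughly, that each factor of $1/\e$ in the index lengthens a single half-graph by one.

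Section \ref{sec:stability} contains the merging lemma and the proof of Theorem \ref{thm:tree}. In Section \ref{sec:regularity} we construct subgroups from approximate stabilisers. Theorem \ref{thm:main} and Corollary \ref{cor:ff} are proved in Section \ref{sec:proof}. In Section \ref{sec:remarks} we prove Theorem \ref{thm:strong}, show that a tower-type index is unavoidable if the good subgroup is to be normal, and list what remains open. The only outside result used in the proofs is Haussler's lemma.

\section{Stability}\label{sec:stability}

Fix $k\geq2$. It will be convenient to work with a finite set $X$ and a family $\cF$ of subsets of $X$. A set $F$ \emph{splits} $Y\subseteq X$ if $Y\cap F$ and $Y\setminus F$ are both non-empty. It \emph{separates} $Y$ from $Y'$ if it contains one of them and is disjoint from the other.

\begin{definition}[Ladder]
A \emph{ladder of length $r\geq0$} consists of points $x_0,\dots,x_r\in X$ and sets $F_1,\dots,F_r\in\cF$ such that $x_i\in F_j$ if and only if $i<j$. The pairs $(F_j,x_j)$ are its \emph{rungs}. For non-empty $Y\subseteq X$, we write $\ell(Y)$ for the greatest length of a ladder whose points lie in $Y$.
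\end{definition}

Deleting rungs from a ladder leaves a ladder. When we say that ladders are disjoint, or that a set contains, splits or separates ladders, we refer to their sets of points.

For a subset $A$ of a finite group $G$ we always take $X:=G$ and $\cF:=\{gA:g\in G\}$. If $A$ is $k$-stable, then $\ell(G)\leq k-1$. Indeed, given a ladder with points $x_0,\dots,x_k$ and sets $g_1A,\dots,g_kA$, the elements $a_i:=g_{k+1-i}^{-1}$ and $b_j:=x_{k-j}$ would satisfy $a_ib_j\in A$ exactly when $i\leq j$.

Our lower bounds mostly come from the following sets, which are relatives of an example of Green and Sanders \cite{GS}.

\begin{example}[Alternating sets are stable]\label{ex:chain}
Let $G=H_0>H_1>\dots>H_r$ be a strictly decreasing chain of finite groups. The \emph{level} of $x\in G$ is the largest $i$ with $x\in H_i$. The \emph{alternating set} $A$ of the chain consists of the elements of odd level. We claim that $A$ is $(r+1)$-stable.

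If $r=0$, then $A$ is empty and the claim holds. Let $r\geq1$, and suppose that $a_ib_j\in A$ exactly when $i\leq j$, for $1\leq i,j\leq r+1$. Replacing $a_i$ by $a_ia_1^{-1}$ and $b_j$ by $a_1b_j$, we may assume that $a_1=1$. Since $A\subseteq H_1$, all the $b_j$ lie in $H_1$, and hence so do all the $a_i$. The set $A':=H_1\setminus A$ is the alternating set of $H_1>\dots>H_r$. For $1\leq i,j\leq r$ we have $a_{r+2-i}b_{r+1-j}\in A'$ exactly when $i\leq j$. This is impossible, as $A'$ is $r$-stable by induction.
\end{example}

For the rest of this section we assume that $(X,\cF)$ has no ladder of length $k$. A probability measure $\lambda$ on $\cF$ defines a pseudometric on $X$ by
\[
d_\lambda(x,y):=\lambda(\{F\in\cF:F\text{ splits }\{x,y\}\}).
\]
Haussler \cite{Haussler} proved that in a family of VC-dimension at most $d$ on a probability space, a subfamily whose pairwise symmetric differences have measure greater than $\eta\in(0,1]$ has at most $e(d+1)(2e/\eta)^d$ members. For $d\geq1$ this is at most $(30/\eta)^d$.

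\begin{lemma}[Separated sets are small]\label{lem:haussler}
Let $0<\eta\leq1$. If $d_\lambda(x,y)>\eta$ for all distinct $x,y\in Z\subseteq X$, then $|Z|\leq(30/\eta)^{k-1}$.
\end{lemma}

\begin{proof}
Apply Haussler's bound to the sets $\{F\in\cF:x\in F\}$, for $x\in X$. If they shattered $F_1,\dots,F_k$, we could choose $x_0,\dots,x_k$ with $x_i\in F_j$ exactly when $i<j$. So their VC-dimension is at most $k-1$.
\end{proof}

The next lemma will be our only means of lengthening a ladder.

\begin{lemma}[Two ladders merge into a longer one]\label{lem:merge}
Let $\Lambda,\Lambda'$ be ladders of length $r$. Suppose that no set of either ladder splits the other, and that some $F\in\cF$ separates $\Lambda$ from $\Lambda'$. Then there is a ladder of length $r+1$ whose points are among those of $\Lambda$ and $\Lambda'$, and each of whose rungs either is a rung of $\Lambda$ or $\Lambda'$, or has $F$ as its set.
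\end{lemma}

\begin{proof}
Let $x_0$ and $x_0'$ be the initial points of $\Lambda$ and $\Lambda'$. By symmetry we may assume that $F$ contains $\Lambda$. Call a rung of either ladder \emph{low} if its set is disjoint from the other ladder, and \emph{high} if its set contains the other ladder. Every rung is low or high. Let $s$ and $s'$ be the numbers of low rungs of $\Lambda$ and $\Lambda'$.

If $s\geq s'$, list $x_0$, then the low rungs of $\Lambda$, then $(F,x_0')$, and then the high rungs of $\Lambda'$, keeping the original order within each ladder. Each listed set contains precisely the listed points that precede its rung. We thus have a ladder of length $s+1+(r-s')\geq r+1$.

If $s<s'$, list $x_0'$, then the low rungs of $\Lambda'$, and then the high rungs of $\Lambda$. For the same reason this is a ladder, of length $s'+(r-s)\geq r+1$. In either case, delete any surplus rungs.
\end{proof}

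A \emph{decision tree} $T$ is a finite rooted binary tree whose internal nodes are labelled by members of $\cF$. A point $x$ determines a path from the root to a leaf, which turns right at a node if $x$ belongs to its label and left otherwise. The number of internal nodes on this path is denoted by $\dep_T(x)$. We say that $T$ \emph{resolves} $Z\subseteq X$ if distinct points of $Z$ reach distinct leaves.

\begin{proposition}[Decision trees resolve few points]\label{prop:decision}
Let $n\geq1$. If $T$ resolves $Z$ and $\dep_T(x)\leq n$ for all $x\in Z$, then $|Z|<(150k^2n)^{k^2}$.
\end{proposition}

\begin{proof}
Put $M:=150k^2n$ and $\beta:=1/(5k^2n)$, so that $30/\beta=M$. Call a ladder \emph{anchored} if, for each of its rungs $(F,x)$, the set $F$ labels a node on the path of $x$. We show by induction on $0\leq j\leq k$ that every $Y\subseteq Z$ with $|Y|\geq M^{kj}$ contains an anchored ladder of length $j$. The case $j=0$ is trivial, and the case $j=k$ gives the proposition.

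Let $j<k$ and $|Y|\geq M^{k(j+1)}$. Walk down from the root, always moving to a child that receives at least as many points of $Y$ as its sibling. After at most $n$ steps we reach a leaf with a single point of $Y$, so at some step we left behind at least $(|Y|-1)/n\geq|Y|/(2n)$ points. Let $F$ be the label of the node at which this happened, and let $Y_0,Y_1\subseteq Y$ be the sets received by its children. Then $F$ separates $Y_0$ from $Y_1$, it occurs on the path of each of their points, and
\[
|Y_0|,|Y_1|\geq|Y|/(2n)\geq2M^{k-1}M^{kj}.
\]

For $i\in\{0,1\}$, let $\lambda_i$ be the distribution of the label obtained by choosing $y\in Y_i$ uniformly and then choosing an internal node on the path of $y$ uniformly. Take a maximal subset of $Y_i$ whose pairwise $d_{\lambda_{1-i}}$-distances exceed $\beta$, and use its points as centres. By Lemma \ref{lem:haussler}, this partitions $Y_i$ into at most $M^{k-1}$ cells, each lying within $d_{\lambda_{1-i}}$-distance $\beta$ of its centre.

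Let $\cL_i$ be a maximal collection of disjoint anchored ladders of length $j$, each contained in a cell of $Y_i$. By induction, each cell has fewer than $M^{kj}$ uncovered points. So $\cL_i$ covers at least half of $Y_i$. As each ladder has at most $k$ points, $|\cL_i|\geq|Y_i|/(2k)$.

Fix $\Lambda_0\in\cL_0$. A set that splits $\Lambda_0$ also splits a pair consisting of the centre of its cell and one of its points. Hence the sets that split $\Lambda_0$ have $\lambda_1$-measure at most $k\beta$. It follows that at most $nk\beta|Y_1|=|Y_1|/(5k)$ points of $Y_1$ have such a set on their path. The ladders in $\cL_1$ are anchored and disjoint, so at most $2/5$ of them have a set that splits $\Lambda_0$. The same holds with $0$ and $1$ interchanged.

A uniformly random pair in $\cL_0\times\cL_1$ therefore satisfies the hypotheses of Lemma \ref{lem:merge} with probability at least $1/5$. The resulting ladder of length $j+1$ lies in $Y$ and is anchored.
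\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
We may assume that the graph is finite. Let $X$ be its vertex set and $\cF$ the family of neighbourhoods, so that there is no ladder of length $k$. A tree of height $h\geq1$ gives a decision tree of depth $h$ resolving $2^h$ points. Thus $2^h<(150k^2h)^{k^2}$, and $h=O(k^2\log k)$.
\end{proof}

We shall apply Proposition \ref{prop:decision} through a weighted variant of the Littlestone dimension, designed to change little when a small proportion of the points is discarded. The count of leaves on which it is based was studied by Bhaskar \cite{Bhaskar}.

\begin{definition}[Rank]
For $Y\subseteq X$, let $\Phi(Y)$ be the maximum of $\sum_{x\in Z}(3/4)^{\dep_T(x)}$ over all $Z\subseteq Y$ and all decision trees $T$ resolving $Z$. The \emph{rank} of a non-empty set $Y$ is $\rho(Y):=\log_{5/4}\Phi(Y)$.
\end{definition}

The maximum exists, since it suffices to consider trees with no label repeated along a path. Both $\Phi$ and $\rho$ are monotone under inclusion. From now on we write
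\[
L:=\log_{5/4}\bigl(6(1500k^4)^{k^2}\bigr)=O(k^2\log k).
\]

\begin{lemma}[Properties of the rank]\label{lem:rank}
Let $Y\subseteq X$ be non-empty.
\begin{enumerate}[(i)]
\item We have $0\leq\rho(Y)\leq L$.
\item If some $F\in\cF$ separates $Y_0$ from $Y_1$, then $\Phi(Y_0\cup Y_1)\geq\frac34(\Phi(Y_0)+\Phi(Y_1))$.
\item There is a probability measure $\nu$ on $Y$ with $\Phi(Y')\geq\nu(Y')\Phi(Y)$ for all $Y'\subseteq Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tree with one node shows that $\Phi(Y)\geq1$. Apply Proposition \ref{prop:decision} to the points of each depth $n\geq1$. Since $n^{k^2}\leq(10k^2)^{k^2}e^{n/10}$ and $\frac34e^{1/10}<\frac56$, we obtain
\[
\Phi(Y)\leq1+\sum_{n\geq1}(3/4)^n(150k^2n)^{k^2}\leq1+5(1500k^4)^{k^2}.
\]
This proves (i). For (ii), attach optimal trees for $Y_0$ and $Y_1$ to a root labelled $F$. For (iii), take an optimal pair $Z,T$ for $Y$, and give each $x\in Z$ the mass $(3/4)^{\dep_T(x)}/\Phi(Y)$.
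\end{proof}

\section{Regularity and goodness}\label{sec:regularity}

The notion of goodness makes sense in any set system, and goes back to \cite{MS}.

\begin{definition}[$\e$-good set]
A non-empty set $Y\subseteq X$ is \emph{$\e$-good} if every $F\in\cF$ satisfies $|Y\cap F|\leq\e|Y|$ or $|Y\setminus F|\leq\e|Y|$.
\end{definition}

For a subgroup this agrees with the definition in the introduction, and every left coset of an $\e$-good subgroup is an $\e$-good set. The following is the extraction argument of Malliaris and Shelah, run with our rank.

\begin{lemma}[Large good subsets exist]\label{lem:goodsubset}
Suppose that $(X,\cF)$ has no ladder of length $k$, and let $0<\delta<1$. Every non-empty $Y\subseteq X$ has a $\delta$-good subset of size at least $\delta^L|Y|$.
\end{lemma}

\begin{proof}
If $Y$ is not $\delta$-good, some $F\in\cF$ divides it into two parts of size greater than $\delta|Y|$. By Lemma \ref{lem:rank}(ii), one part $Y'$ has $\Phi(Y')\leq\frac23\Phi(Y)$, and hence $\rho(Y')\leq\rho(Y)-1$. Pass to $Y'$ and repeat. By Lemma \ref{lem:rank}(i) there are at most $L$ steps.
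\end{proof}

Until the end of the proof of Theorem \ref{thm:main}, $A$ is a $k$-stable subset of a finite group $G$. Left translation permutes $\cF$, so it takes ladders to ladders and preserves $\Phi$.

We now show that a subgroup which is not good breaks up into well-separated cosets. This is a sharper form of the mechanism in \cite[Section 3]{Conant}. There the gap appears at a scale $\e^{O_k(1)}$, whereas we need to find it within a constant factor of $\e$.

\begin{proposition}[Failure of goodness creates a gap]\label{prop:gap}
Let $0<\e<1/2$, and suppose that $K\leq G$ is not $\e$-good. Then there are a proper subgroup $H<K$, a probability measure $\lambda$ on $\cF$, and $\eta\in(0,1/30]$ with the following properties.
\begin{enumerate}[(i)]
\item Writing $\Delta:=\rho(K)-\rho(H)$, we have $\Delta\geq1$ and $\eta\geq2^{-10\Delta}\e$.
\item For $x,y\in K$, we have $d_\lambda(x,y)\leq6\eta$ if $xH=yH$, and $d_\lambda(x,y)>30\eta$ otherwise.
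\end{enumerate}
\end{proposition}

\begin{proof}
Choose $F_0\in\cF$ whose density $\alpha$ in $K$ lies in $(\e,1-\e)$. Let $\lambda$ be the distribution of $gF_0$ for $g$ uniform in $K$. Then $d_\lambda$ is invariant under left translation by $K$. Writing $\|x\|:=d_\lambda(1,x)$, we have for $x,y\in K$ that
\[
d_\lambda(x,y)=\|x^{-1}y\|\qquad\text{and}\qquad\|xy\|\leq\|x\|+\|y\|.
\]
If $g$ and $x$ are independent and uniform in $K$, then so are $g^{-1}$ and $g^{-1}x$. Hence the average of $\|x\|$ over $K$ is $2\alpha(1-\alpha)>\e$.

For $j\geq1$, set $\eta_j:=32^{-j}\e$ and $B_j:=\{x\in K:\|x\|\leq\eta_j\}$. We claim that
\begin{equation}\label{eq:double}
\text{if $x\in K$ and $\|x\|\geq6\eta_j$, then }\ \rho(B_j\cup xB_j)\geq\rho(B_j)+1.
\end{equation}
To prove this, let $\nu$ be the measure on $B_j$ from Lemma \ref{lem:rank}(iii). Choose $F$ according to $\lambda$, conditioned on splitting $\{1,x\}$, and put
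\begin{align*}
Y_0&:=\{y\in B_j:F\text{ does not split }\{1,y\}\},\\
Y_1&:=\{y\in B_j:F\text{ does not split }\{x,xy\}\}.
\end{align*}
For each $i$, a given $y\in B_j$ lies outside $Y_i$ with probability at most $\|y\|/\|x\|\leq1/6$. So for some $F$ we have $\nu(Y_0)+\nu(Y_1)\geq5/3$. This $F$ separates $Y_0$ from $xY_1$, and therefore
\[
\Phi(B_j\cup xB_j)\geq\tfrac34\bigl(\Phi(Y_0)+\Phi(Y_1)\bigr)\geq\tfrac54\Phi(B_j),
\]
which is \eqref{eq:double}.

Some $x\in K$ has $\|x\|>\e$, so \eqref{eq:double} gives $\rho(B_1)\leq\rho(K)-1$. Ranks are non-negative, so there is a least $j\geq1$ with $\rho(B_{j+1})>\rho(B_j)-1$. For this $j$ we have $\rho(B_j)\leq\rho(K)-j$. Set $\eta:=\eta_{j+1}$.

No $x\in K$ satisfies $6\eta\leq\|x\|\leq31\eta$. Indeed, such an $x$ would have $B_{j+1}\cup xB_{j+1}\subseteq B_j$, and \eqref{eq:double} would contradict the choice of $j$. Consequently $H:=\{x\in K:\|x\|\leq6\eta\}$ is closed under multiplication, so is a subgroup, and (ii) holds. Finally, $H\subseteq B_j$ gives $\Delta\geq j\geq1$. Thus $H\neq K$ and $\eta=2^{-5(j+1)}\e\geq2^{-10\Delta}\e$.
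\end{proof}

Iterating this gives a first regularity lemma. We shall apply it only with an error parameter depending on $k$, so that its exponent affects only $C_k$.

\begin{corollary}[A crude regularity lemma]\label{cor:crude}
Let $0<\delta<1/2$. Every subgroup $K\leq G$ has a $\delta$-good subgroup $K'$ with
\[
[K:K']\leq(2^{10}/\delta)^{k(\rho(K)-\rho(K'))}.
\]
\end{corollary}

\begin{proof}
If $K$ is $\delta$-good, take $K':=K$. Otherwise apply Proposition \ref{prop:gap} with $\delta$ in place of $\e$. Lemma \ref{lem:haussler}, applied to a set of coset representatives, gives
\[
[K:H]\leq\eta^{-(k-1)}\leq(2^{10}/\delta)^{k(\rho(K)-\rho(H))}.
\]
Now apply induction on the order of the subgroup to $H$.
\end{proof}

In the opposite direction, a subgroup that is good for an alternating set has to lie far down the chain.

\begin{lemma}[Good subgroups descend the chain]\label{lem:descend}
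Suppose that $A$ is the alternating set of $H_0>\dots>H_r$. Let $0\leq i<r$, and let $H_{i+1}\leq N\leq H_i$ with $[N:H_{i+1}]\leq q$. If $\e<1/(2q)$, then every $\e$-good subgroup $H\leq N$ is contained in $H_{i+1}$.
\end{lemma}

\begin{proof}
Suppose not, and let $H':=H\cap H_{i+1}$, so that $2\leq[H:H']\leq q$. At least half of the elements of $H_{i+1}$ have level $i+1$, so the same is true of some coset $gH'$ with $g\in H_{i+1}$. Thus $gH$ has at least $|H|/(2q)$ elements of level $i+1$. The set $gH\setminus gH'$ has at least $|H|/2$ elements, all of level $i$. So $H$ is not $\e$-good.
\end{proof}

\section{Building a ladder in the absence of efficient regularity}\label{sec:proof}

Haussler's lemma charges a factor of $\eta^{-(k-1)}$ for each step in a chain of subgroups. To reach the exponent $k-1$ for the whole chain, we must instead charge each step according to the amount by which it shortens the longest ladder. This is the purpose of Proposition \ref{prop:count} below, in which we start from a ladder inside a subgroup and lengthen it using the cosets.

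Fix the constants
\[
\delta:=\frac1{20k^4},\qquad Q:=4\delta^{-L},\qquad P:=(2^{10}/\delta)^k.
\]
Given a $\delta$-good subgroup $H$ and $F\in\cF$, let $\overline F$ be the set of left cosets $C$ of $H$ with $|C\setminus F|\leq\delta|H|$. Every other left coset $C$ has $|C\cap F|\leq\delta|H|$.

\begin{proposition}[Many separated cosets lengthen a ladder]\label{prop:count}
Let $H\leq K\leq G$, where $H$ is $\delta$-good. Let $\cC$ be a set of left cosets of $H$ in $K$, let $\lambda$ be a probability measure on $\cF$, and let $0<\eta\leq1$. Suppose that
\[
\lambda(\{F:\overline F\text{ splits }\{C,C'\}\})\geq\eta
\]
for all distinct $C,C'\in\cC$. Then $|\cC|\leq(Q/\eta)^{\ell(K)-\ell(H)}$.
\end{proposition}

\begin{proof}
The sets $\overline F\cap\cC$ form a set system on $\cC$, which we call the \emph{quotient system}. It has no ladder of length $k$. Indeed, given $F_1,\dots,F_k\in\cF$, the inequality $k\delta<1$ shows that each coset $C$ contains a point $x$ such that, for every $j$, we have $x\in F_j$ exactly when $C\in\overline{F_j}$. So such a ladder would lift to $G$.

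Put $r:=\ell(H)$, $m_0:=0$, and $m_j:=(Q/\eta)^{j-1}$ for $j\geq1$. Say that $C\in\cC$ is \emph{$j$-full} for a set $Y\subseteq K$ if
\[
|C\setminus Y|\leq\frac{k-j}{2k^2}|H|.
\]
We prove the following statement by induction on $0\leq j\leq k-r$.
\begin{itemize}
\item[$(*_j)$] If more than $m_j$ members of $\cC$ are $j$-full for $Y\subseteq K$, then $Y$ contains a ladder of length $r+j$.
\end{itemize}
The proposition follows on taking $Y=K$ and $j=\ell(K)-r+1$.

For $j=0$, let $C$ be $0$-full for $Y$, and let $\Lambda$ be a ladder of length $r$ in $H$. If $g$ is uniform in $C$, then so is each of the $r+1\leq k$ points of $g\Lambda$. The expected number of these points outside $Y$ is at most $1/2$, so some $g\Lambda$ lies in $Y$.

Now assume $(*_j)$, where $j<k-r$. Let $\cD$ be the set of members of $\cC$ that are $(j+1)$-full for $Y$, and suppose that $m:=|\cD|>m_{j+1}$. In particular $m\geq2$.

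We first find $F\in\cF$ and $\cD_0,\cD_1\subseteq\cD$ such that $\overline F$ separates $\cD_0$ from $\cD_1$, and each $\cD_i$ is $\delta$-good in the quotient system and has more than $2m_j$ members. If $j=0$, two distinct singletons will do. If $j\geq1$, averaging over $\lambda$ gives $F$ such that $\overline F$ splits at least an $\eta$-fraction of the pairs in $\cD$. Let $s\geq1$ be the size of the smaller of the two parts into which it divides $\cD$. Then $2s(m-s)\geq\eta m(m-1)$, so $s\geq\eta m/2$. Lemma \ref{lem:goodsubset}, applied in the quotient system to each part, gives $\delta$-good sets $\cD_0,\cD_1$ of size at least
\[
\delta^L\eta m/2>\delta^L\eta m_{j+1}/2=2m_j.
\]

Let $U_i\subseteq K$ be the union of the cosets in $\cD_i$. Since $\cD_i$ and each of its members are $\delta$-good, $U_i$ is $2\delta$-good. Thus for each $F'\in\cF$ one of $U_i\cap F'$ and $U_i\setminus F'$ has size at most $2\delta|U_i|$. Denote this set by $E_i(F')$. By the choice of $F$, it separates $U_0\setminus E_0(F)$ from $U_1\setminus E_1(F)$.

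Next, let $\cL_i$ be a maximal collection of disjoint ladders of length $r+j$ in $Y\cap U_i$, and let $Y_i$ be the set of points of $Y\cap U_i$ left uncovered. By $(*_j)$, at most $m_j<|\cD_i|/2$ cosets are $j$-full for $Y_i$. Every other member of $\cD_i$ is $(j+1)$-full for $Y$ but not $j$-full for $Y_i$, so at least $|H|/(2k^2)$ of its points are covered. Each ladder has $r+j+1\leq k$ points, whence
\[
|\cL_i|\geq\frac{|U_i|}{4k^3}.
\]

Choose $\Lambda_0\in\cL_0$ and $\Lambda_1\in\cL_1$ independently and uniformly. The ladders in $\cL_i$ are disjoint, so for any fixed $F'\in\cF$ the probability that $\Lambda_i$ meets $E_i(F')$ is at most $8k^3\delta=2/(5k)$. Condition on $\Lambda_{1-i}$, and apply this bound to $F$ and to each set of $\Lambda_{1-i}$. These are at most $k$ sets, so with probability at least $3/5$ the ladder $\Lambda_i$ avoids $E_i(F')$ for all of them. With probability at least $1/5$ this happens for both values of $i$.

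In that event $F$ separates $\Lambda_0$ from $\Lambda_1$, and no set of either ladder splits the other. Lemma \ref{lem:merge} gives a ladder of length $r+j+1$ in $Y$, which proves $(*_{j+1})$.
\end{proof}

Combining this with the results of Section \ref{sec:regularity}, we obtain the step that will be iterated.

\begin{proposition}[Each factor of $1/\e$ costs a rung]\label{prop:step}
Let $0<\e<1/2$, and suppose that $K\leq G$ is not $\e$-good. Then there is a subgroup $K'<K$ such that $t:=\ell(K)-\ell(K')\geq1$ and
\[
[K:K']\leq\bigl(2^{10L}Q/\e\bigr)^{t}\,P^{\rho(K)-\rho(K')}.
\]
\end{proposition}

\begin{proof}
Take $H,\lambda,\eta$ from Proposition \ref{prop:gap}, and note that $\eta\geq2^{-10L}\e$. Corollary \ref{cor:crude} gives a $\delta$-good subgroup $K'\leq H$ with
\begin{equation}\label{eq:crude}
[H:K']\leq P^{\rho(H)-\rho(K')}\leq P^{\rho(K)-\rho(K')}.
\end{equation}
Let $R$ be a set of representatives for the left cosets of $H$ in $K$, and put $\cC:=\{xK':x\in R\}$. We form the sets $\overline F$ with respect to $K'$.

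Call $F$ \emph{atypical} at $x\in R$ if exactly one of the statements $x\in F$ and $xK'\in\overline F$ holds. In that case $F$ splits $\{x,xh\}$ for at least half of all $h\in K'$. Since $d_\lambda(x,xh)\leq6\eta$ for every $h\in K'$, the sets atypical at $x$ have $\lambda$-measure at most $12\eta$. For distinct $x,y\in R$, it follows that $\overline F$ splits $\{xK',yK'\}$ with probability at least $d_\lambda(x,y)-24\eta>\eta$.

Proposition \ref{prop:count}, applied to $K'\leq K$, now gives
\[
2\leq[K:H]=|\cC|\leq(Q/\eta)^t\leq(2^{10L}Q/\e)^t.
\]
Hence $t\geq1$, and multiplying by \eqref{eq:crude} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $C_k:=(2^{10L}Q)^{k-1}P^L$. Then $\log C_k=O(kL\log k)=O(k^3\log^2k)$.

If $\e\geq1/2$, then $G$ itself is $\e$-good. Otherwise, start from $G$ and apply Proposition \ref{prop:step} repeatedly until an $\e$-good subgroup $H$ is reached. The process ends because $\ell$ decreases at each step. The exponents telescope, giving
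\[
[G:H]\leq\bigl(2^{10L}Q/\e\bigr)^{\ell(G)-\ell(H)}P^{\rho(G)-\rho(H)}\leq C_k\e^{-(k-1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ff}]
The upper bound is Theorem \ref{thm:main}, since subgroups of $\F_p^n$ are subspaces. The lower bound is trivial unless $\e<1/(2p)$. In that case, let $q=p^m$ be the largest power of $p$ below $1/(2\e)$. Then $m\geq1$ and $m\geq\log_p(1/\e)-2$.

For any $n\geq(k-1)m$, take subspaces $\F_p^n=H_0>\dots>H_{k-1}$ with successive indices $q$. Their alternating set is $k$-stable by Example \ref{ex:chain}. Applying Lemma \ref{lem:descend} with $N=H_i$ for $i=0,\dots,k-2$ shows that every $\e$-good subspace lies in $H_{k-1}$, and so has codimension at least $(k-1)m$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Proposition \ref{prop:step} allows the error parameter to change from one step to the next, and this is all that is needed for the stronger approximation.

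\begin{proof}[Proof of Theorem \ref{thm:strong}(a)]
Let $K_0:=G$. Given $K_i$, write $n_i:=[G:K_i]$, and stop if $K_i$ is $(\e/n_i)$-good. Otherwise $\e/n_i<1/2$, and Proposition \ref{prop:step} gives $K_{i+1}<K_i$ with
\[
t_i:=\ell(K_i)-\ell(K_{i+1})\geq1\qquad\text{and}\qquad[K_i:K_{i+1}]\leq(C_kn_i/\e)^{t_i}.
\]
Thus $z_i:=C_kn_i/\e$ satisfies $z_{i+1}\leq z_i^{1+t_i}\leq z_i^{2^{t_i}}$. Since $\sum_it_i\leq k-1$, the process stops at a subgroup $H$ whose index $n$ satisfies $C_kn/\e\leq(C_k/\e)^{2^{k-1}}$, as required.

Let $D$ be the union of the left cosets of $H$ in which $A$ has density greater than $1/2$. Each of the $n$ cosets contributes at most $\e|H|/n$ elements to $A\triangle D$.
\end{proof}

For the lower bound we interleave two chains, so that descending one of them forces a longer descent in the other.

\begin{proof}[Proof of Theorem \ref{thm:strong}(b)]
Let $r:=\lfloor(k-1)/4\rfloor\geq1$. Let $q$ be the largest power of $p$ below $1/(4p\e)$, so that $q\geq p$ and $q\geq1/(4p^2\e)$. Define $u_0:=v_0:=0$ and
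\[
u_{i+1}:=u_i+v_i+1,\qquad v_{i+1}:=u_{i+1}+v_i+1.
\]
Then $u_{i+1}+v_{i+1}\geq2(u_i+v_i+1)$, so $u_r+v_r\geq2^r$. For large $n$ we may write $\F_p^n=\F_p\times U\times V$ and choose chains of subspaces $U=U_0>\dots>U_r$ and $V=V_0>\dots>V_r$ with $[U:U_i]=q^{u_i}$ and $[V:V_i]=q^{v_i}$. Let $B\subseteq U$ and $B'\subseteq V$ be their alternating sets, and put
\[
A:=(\{0\}\times B\times V)\cup(\{1\}\times U\times B').
\]

We first check that $A$ is $(4r+1)$-stable, and hence $k$-stable. Suppose that $a_i+b_j\in A$ exactly when $i\leq j$, for $1\leq i,j\leq4r+1$. Since $a_i+b_{4r+1}\in A$ and $a_1+b_j\in A$, the first coordinates of the $a_i$ take at most two values, as do those of the $b_j$. So there are $r+1$ indices $i$ on which the first coordinates of $a_i$ and of $b_i$ are both constant. The two constants sum to $0$ or $1$. Projecting to $U$ or to $V$ accordingly contradicts Example \ref{ex:chain}.

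Now suppose that $|A\triangle D|\leq\e|H|$ for a union $D$ of cosets of $H$. Identify $U\times V$ with $\{0\}\times U\times V$, and put $H':=H\cap(U\times V)$. Every $h\in H'$ fixes $D$, so
\begin{equation}\label{eq:shift}
|A\triangle(A+h)|\leq2\e|H|\leq2p\e|H'|<\frac{|H'|}{2q}.
\end{equation}
We show by induction that $H'\leq U_i\times V_i$ for $i\leq r$. Assume this for some $i<r$. Then $|H'|\leq|U_i||V_i|=q|U_{i+1}||V|$. Suppose that some $h\in H'$ lies outside $U_{i+1}\times V$. Adding $h$ takes every point of $U\times V$ whose $U$-coordinate has level $i+1$ to one whose $U$-coordinate has level $i$. Hence
\[
|A\triangle(A+h)|\geq\tfrac12|U_{i+1}||V|\geq\frac{|H'|}{2q},
\]
contrary to \eqref{eq:shift}. So $H'\leq U_{i+1}\times V_i$, and $|H'|\leq|U_{i+1}||V_i|=q|U||V_{i+1}|$. The same argument in $\{1\}\times U\times V$, using levels in $V$, gives $H'\leq U_{i+1}\times V_{i+1}$.

We conclude that $H$ has index at least $[U\times V:H']\geq q^{u_r+v_r}\geq q^{2^r}$.
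\end{proof}

One might hope for a smaller exponent than $k-1$ if only the weak approximation $|A\triangle D|\leq\e|G|$ is required. A standard construction rules this out in every odd characteristic.

\begin{example}[The weak approximation also needs exponent $k-1$]
Let $q$ be a power of an odd prime, let $G:=\F_q^{k-2}\times\F_q$, and let $A:=\{(x,t):t=x\cdot x\}$. For $a=(x,t)$ and $b=(y,s)$, define non-zero vectors in $\F_q^k$ by
\[
u(a):=(1,\ t-x\cdot x,\ x),\qquad v(b):=(s-y\cdot y,\ 1,\ -2y).
\]
Then $a+b\in A$ if and only if $u(a)\cdot v(b)=0$. Suppose that $a_i+b_j\in A$ exactly when $i\leq j$, for $1\leq i,j\leq k$. For $i<k$, the vector $v(b_i)$ annihilates $u(a_1),\dots,u(a_i)$ but not $u(a_{i+1})$, so the $u(a_i)$ form a basis. But $v(b_k)\neq0$ annihilates all of them. This contradiction shows that $A$ is $k$-stable.

For $h=(y,s)\neq0$, the equation $2x\cdot y+y\cdot y=s$ holds for at most a $1/q$ fraction of all $x$. Hence $|A\triangle(A+h)|\geq|A|=|G|/q$. If $\e<1/(2q)$ and $|A\triangle D|\leq\e|G|$ for a union $D$ of cosets of $H$, then $H$ must be trivial, and so has index $q^{k-1}$.
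\end{example}

The subgroup in Theorem \ref{thm:main} need not be normal. Conant \cite[Section 4.1]{Conant} obtains a normal subgroup whose index is a tower of height $O_k(1)$ in $1/\e$, and raises the possibility of a better bound when only goodness is required. Alternating sets show that a tower of height growing with $k$ is necessary.

\begin{example}[Normal good subgroups need tower-type index]
Let $q\geq2$ be an integer with $\e<1/(2q)$. Let $G_0$ be the trivial group, and let $G_{i+1}:=(\Z/q\Z)^{G_i}\rtimes G_i$ be the regular wreath product. Put $G:=G_{k-1}$, and let $N_i$ be the kernel of the projection $G\to G_i$. Then $N_i/N_{i+1}\cong(\Z/q\Z)^{G_i}$. Let $H_0:=G$, and let $H_{i+1}\leq N_i$ be the preimage of the functions that vanish at the identity of $G_i$. Thus $H_{i+1}$ has index $q$ in $N_i\leq H_i$, and the intersection of its conjugates in $G$ is $N_{i+1}$.

The alternating set of $H_0>\dots>H_{k-1}$ is $k$-stable. Let $H$ be normal in $G$ and $\e$-good for this set. If $H\leq N_i$ with $i<k-1$, then $H\leq H_{i+1}$ by Lemma \ref{lem:descend}, and so $H\leq N_{i+1}$ by normality. Therefore $H$ is trivial. Since $|G_{i+1}|\geq q^{|G_i|}$, its index is at least a tower of $q$'s of height $k-1$.
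\end{example}

Theorem \ref{thm:tree} also has a consequence for graphs. Coregliano and Jeronimo \cite{CJ} show that large graphs of Littlestone dimension at most $h$ have stable regular equipartitions with $(1+o(1))\e^{-h-1}$ parts, where $h$ is fixed and $\e\to0$. For $k$-stable graphs the number of parts is therefore $O_k(\e^{-O(k^2\log k)})$, whereas Hodges's bound gives an exponent that is exponential in $k$.

We have not determined the best dependence on $k$ in three places. First, can $C_k$ in Theorem \ref{thm:main} be taken to be $2^{O(k)}$? This would make the error in Corollary \ref{cor:ff} linear in $k$. Secondly, is the height in Theorem \ref{thm:tree} in fact $O(k)$? Finally, Theorem \ref{thm:strong} places the optimal exponent for the approximation $|A\triangle D|\leq\e|H|$ between $2^{\lfloor(k-1)/4\rfloor}$ and $2^{k-1}-1$, and we do not know its exact value.

\end{document}
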